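\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\der{\partial}
\def\OO{{\cal O}}
\def\ad{{\rm ad}}
\def\gr{{\rm gr}}
\def\symb{{\rm sb}}
\def\init{{\rm in}}
\def\ord{{\rm ord}}
\def\Frac{{\rm Frac}}

\begin{document}

\title{Generalized Weyl algebras and a classification of\\ bispectral ordinary differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the bispectral problem of Duistermaat and Gr\"unbaum for scalar ordinary differential operators of arbitrary order and rank. An operator $L$ is bispectral iff a power of $\ad(L)$ kills a non-constant function. This happens iff, up to a change of variable and conjugation by a function, $L$ is a rational Darboux transform of a polynomial in a {\em basic} operator. The basic operators are obtained from the canonical generators of a generalized Weyl algebra by elementary automorphisms; they include the Airy and Bessel operators. The bispectral eigenfunctions are classified as well. The main step also shows that a finitely generated complex domain of Gelfand-Kirillov dimension $2$ with two non-commuting locally ad-nilpotent elements is an order in the Weyl skew field equivalent to a generalized Weyl algebra.

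{\em Key Words: bispectral problem, ad-condition, generalized Weyl algebra, the Weyl skew field, Darboux transformation, centralizer, locally nilpotent derivation.}

{\em Mathematics subject classification 2020: 16S32, 16W25, 34L05, 37K35.}
\end{abstract}

\section{Introduction}

The ground field is $\C$. A {\em function} of one variable is a meromorphic function on a disc, and the disc is replaced by a smaller one whenever this is convenient. An {\em operator} is a linear ordinary differential operator whose coefficients are functions. Two operators are {\em equivalent} if one is obtained from the other by a change of variable and conjugation by a nonzero function. We write $\der:=\frac{d}{dx}$, $A_1:=\C\langle x,\der\rangle$ for the Weyl algebra, $R:=\C(x)[\der]$, and $D:=\Frac(A_1)=\Frac(R)$ for the Weyl skew field. The map $b\mapsto Lb-bL$ is denoted by $\ad(L)$.

The centralizer $\ker\ad(L)$ of an operator $L$ is described by the theorems of Burchnall and Chaundy \cite{BC} and Amitsur \cite{Ami}. Bavula \cite{Bav10} extended this description to polynomial integro-differential operators, in a study built on generalized Weyl algebras and the skew field $D$. The higher kernels $\ker\ad(L)^m$ are much less understood. In this paper we find all the operators $L$ for which one of these kernels contains a non-constant function. This turns out to be equivalent to the following problem.

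\medskip

{\bf The bispectral problem, \cite{DG}}. A nonzero holomorphic function $\psi(x,z)$ on a product of two discs is called {\em bispectral} if
\begin{equation}\label{bisp}
L(x,\der_x)\psi=\varphi(z)\psi,\qquad \Lambda(z,\der_z)\psi=\theta(x)\psi
\end{equation}
for some operators $L$, $\Lambda$ and non-constant functions $\varphi$, $\theta$. Then $L$ is called a {\em bispectral operator}. The problem is to find all such $L$ and $\psi$.

In 1986, Duistermaat and Gr\"unbaum \cite{DG} showed that (\ref{bisp}) implies the {\em ad-condition} $\ad(L)^m(\theta)=0$, and they solved the problem for operators of order two. Wilson \cite{Wil} solved it for operators of rank one, i.e., those commuting with an operator of coprime order. Families of higher rank were constructed from the Airy and Bessel operators by Bakalov, Horozov and Yakimov \cite{BHY1,BHY2} and by Kasman and Rothstein \cite{KR}, and from automorphisms of $A_1$ in \cite{BHY3}. Classifications were then obtained for operators of prime order (Horozov \cite{Hor1}), for Fuchsian operators (Horozov and Milanov \cite{HM}) and for normalized operators in $A_1$ (Horozov \cite{Hor2}). We know of no classification that covers all operators.

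\medskip

{\bf Generalized Weyl algebras and their frames}. For a polynomial $a$ of degree $n\geq1$, let $W_a$ be the subalgebra of $R$ generated by the triple
\begin{equation}\label{stfr}
(X,H,Y)=\bigl(x,\;x\der,\;x^{-1}a(x\der)\bigr).
\end{equation}
It is a generalized Weyl algebra \cite{Bav92,BJ} with defining relations
\begin{equation}\label{rel}
[H,X]=X,\quad [H,Y]=-Y,\quad XY=a(H),\quad YX=a(H+1).
\end{equation}
For $a(t)=t$ it is $A_1$. In general, $Y$ is a Bessel operator of order $n$ written in the variable $x=u^n$. We call (\ref{stfr}) the {\em standard frame}. A {\em frame} of $W_a$ is a triple obtained from it by finitely many of the following moves:
\begin{enumerate}
\item[(M1)] $(X,H,Y)\mapsto(Y,-H,X)$; here $a(t)$ is replaced by $a(1-t)$ in (\ref{rel}).
\item[(M2)] $(X,H,Y)\mapsto(X,\,H+\gamma X^k,\,X^{-1}a(H+\gamma X^k))$, where $\gamma\in\C$ and $k\geq1$.
\end{enumerate}
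The move (M2) is the automorphism $\exp\ad(-\gamma X^k/k)$. So every frame generates the algebra, with defining relations (\ref{rel}) for a polynomial of degree $n$. For every frame, the elements $X^iH^j$ ($i,j\geq0$) and $Y^iH^j$ ($i\geq1$, $j\geq0$) form a basis, and $\ad(X)$ is locally nilpotent. Moreover, $\C[X]\backslash\{0\}$ is a left and right Ore set, and the localization at it is the principal ideal domain $\C(X)[H]$. For the standard frame this localization is $R$.

\medskip

{\it Definition}. A {\em basic operator} is the first entry of a frame of some $W_a$, provided that this entry has positive order.

\medskip

The main results are proved in Section \ref{CLASS}.
\begin{itemize}
\item (Theorem \ref{main}) {\em For an operator $L$ of positive order the following are equivalent.}
\begin{enumerate}
\item {\em $L$ is bispectral.}
\item {\em $\ad(L)^m(\theta)=0$ for some $m\geq 1$ and some non-constant function $\theta$.}
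\item {\em $L$ is equivalent to an operator $L'\in R$ such that $L'P=Pf(L_0)$, where $0\neq P\in R$, $f$ is a non-constant polynomial and $L_0$ is a basic operator.}
\end{enumerate}
\item (Theorem \ref{func}) {\em Up to changes of the two variables and multiplication by functions of one variable, the bispectral functions are precisely the functions $P\psi_0$. Here $(L_0,H_0,Y_0)$ is a frame with $L_0$ basic, $\psi_0\neq 0$ satisfies $L_0\psi_0=z\psi_0$ and $H_0\psi_0=-z\der_z\psi_0$, and $P$ is a right factor in $R$ of a nonzero polynomial in $L_0$.}
\end{itemize}
The implication $(1\Rightarrow2)$ is from \cite{DG}, and $(3\Rightarrow1)$ is the method of \cite{BHY1}; we include the short proofs. The new implication is $(2\Rightarrow3)$.

In Section \ref{NORMAL}, an algebra $B$ containing $L$ and $\theta$ is brought to a normal form, and the finite singular points of $L$ are shown to be regular. The first part refines arguments of \cite{DG,Wil}. The second uses a calculation of the kind introduced by Dixmier \cite{Dix} and Joseph \cite{Jos}.

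In Section \ref{ORDERS}, we attach a generalized Weyl algebra to $B$. This is the main step. At each singular point, a count of the orders of operators in a lattice bounds the degree of the minimal polynomial of the residue, and that polynomial gives $a$. One consequence is a noncommutative counterpart of the description of Danielewski surfaces in \cite{BM}.
\begin{itemize}
\item (Corollary \ref{GK2}) {\em A finitely generated domain of Gelfand-Kirillov dimension $2$ with two non-commuting locally ad-nilpotent elements is isomorphic to an order in $D$ that is equivalent to some $W_a$.}
\end{itemize}

In Section \ref{DESCENT}, the order of $L$ is lowered by changing the frame. This adapts the reduction that Dixmier \cite{Dix} used for $A_1$. It was carried out for the algebras $W_a$ by Bavula and Jordan \cite{BJ}; for algebras Morita equivalent to $A_1$, see Berest and Wilson \cite{BW}.

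\section{A normal form and the Fuchs condition}\label{NORMAL}

In this section and the next two we work under the following assumption.

\medskip

$(*)$ {\em $L$ is an operator of order $N\geq1$, $B$ is an algebra of operators that contains $L$ and a non-constant function $\theta$, and $\ad(L)$ is locally nilpotent on $B$.}

\medskip

If $\ad(L)^m(\theta)=0$ then $B=\C\langle L,\theta\rangle$ satisfies $(*)$. Let $B_0$ be the algebra of functions contained in $B$. The aim of the section is to put $B$ inside $R$ (Proposition \ref{nf}) and to bound the poles of $L$ (Lemma \ref{fuchs}).

Choose a variable $u$ such that $L=\der_u^N+\cdots$. The {\em symbol} of an operator $b=g(u)\der_u^k+\cdots$ of order $k$ is $\symb(b):=g(u)\xi^k$. For a space $M$ of operators, $\gr(M)=\bigoplus_k\gr_k(M)$ is the span of the symbols of its elements. If $g^{(j)}\neq0$ then
\begin{equation}\label{sbad}
\symb\bigl(\ad(L)^j(b)\bigr)=N^jg^{(j)}(u)\,\xi^{k+j(N-1)}.
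\end{equation}
Hence $\gr(B)\subseteq\C[u,\xi]$ and $B_0\subseteq\C[u]$. Let the group $\mu_n$ of $n$'th roots of unity act by $(u,\xi)\mapsto(\zeta u,\zeta^{-1}\xi)$, and put
$$\Gamma:=\C[u,\xi]^{\mu_n}=\C[u^n,u\xi,\xi^n].$$

\begin{proposition}\label{nf}
After a translation of $u$ and a conjugation by a function, there is a divisor $n$ of $N$ such that the following statements hold with $x:=u^n$.
\begin{enumerate}
\item $B\subseteq R$, $B_0\subseteq\C[x]$ and $\Frac(B_0)=\C(x)$. Every element of $R$ has the form $g^{-1}b$ with $0\neq g\in B_0$ and $b\in B$.
\item $L=\der_u^N+V_2\der_u^{N-2}+\cdots+V_N$, where all $V_j\in\C(u)$.
\item $\gr(B)\subseteq\Gamma$, and $B=\sum_i\C[\theta]\,b_i\,\C[L]$ for finitely many $b_i\in B$. The algebra $B$ is finitely generated and Noetherian, and $\Frac(B)=D$.
\end{enumerate}
\end{proposition}

{\it Proof}. 1. The field $F:=\Frac(B_0)\subseteq\C(u)$ contains a non-constant polynomial. By L\"uroth's theorem, $F=\C(x)$ for a polynomial $x=x(u)$, of degree $n$ say. Then $B_0\subseteq\C[u]\cap\C(x)=\C[x]$.

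If $b=g\der_x^k+\cdots\in B$ then $\ad(\theta)^k(b)=\pm k!\,g\,(d\theta/dx)^k\in B_0$, so $g\in F$. For $b=L$ this gives $x'(u)^N=p(x(u))$ with $p\in\C(x)$. If the map $u\mapsto x(u)$ has ramification index $e$ at a point over $c\in\C$, then $\ord_c(p)=N(1-1/e)$. So $e=e_c$ depends only on $c$. Counting the zeros of $x'$ we get
$$n-1=\sum_c n(1-1/e_c).$$
Each nonzero summand is at least $n/2$. Hence either $n=1$, or there is a single critical value and $e_c=n$ there. After a translation of $u$ and an affine change of $x$ we have $x=u^n$. Since $x'(u)^N\in\C(u^n)$, $n$ divides $N$.

The element $\delta:=\ad(\theta)^{N-1}(L)\in B$ has order one, and its leading coefficient with respect to $\der_x$ lies in $F$. After a conjugation by a function, $\delta\in F\der_x$, so $R=\sum_kF\delta^k$. In particular, every element of $R$ has the form $g^{-1}b$. If $b\in B$ has order $k$, then $g_1b-g_2\delta^k$ is an element of $B$ of lower order for suitable $g_1,g_2\in B_0\backslash\{0\}$. By induction, $B\subseteq R$.

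2. The algebra $R$ is the algebra of $\mu_n$-invariants of $\C(u)[\der_u]$. So the coefficient $V_1$ of $\der_u^{N-1}$ in $L$ satisfies $V_1du\in\C(x)dx$. Conjugation by $\exp(N^{-1}\int V_1du)$ removes $V_1$ and preserves $R$, $B_0$ and all symbols.

3. The symbols of elements of $B$ are invariant polynomials. The ring $\C[u,\xi]$ is a finite module over $\C[\theta,\xi^N]$, hence so is $\gr(B)$. Lifting homogeneous generators we get the elements $b_i$. As $\gr(B)$ is Noetherian, so is $B$, and $\Frac(B)=D$ by statement 1. $\Box$

\medskip

We use the Poisson bracket with $\{\xi,u\}=1$, and the following standard remark. Suppose that a degree function has a commutative domain as its graded ring, with this bracket induced by the commutator. Write $\overline b$ for the leading form of $b$ and $\eta:=\{\overline L,\cdot\}$. Whenever $\eta^k(\overline b)\neq0$, it is the leading form of $\ad(L)^k(b)$. Therefore,
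\begin{equation}\label{nil}
\mbox{for every $0\neq b\in B$, \ $\eta^k(\overline b)=0$ \ for $k\gg0$.}
\end{equation}

\begin{lemma}\label{fuchs}
At every point $u_0\in\C$, the function $V_j$ has a pole of order at most $j$.
\end{lemma}

{\it Proof}. Suppose that $\rho:=\max_j\bigl(-\ord_{u_0}(V_j)/j\bigr)>1$. Put $v:=u-u_0$ and
$$\deg\Bigl(\sum_j g_j\der_u^j\Bigr):=\max_j\bigl(\rho j-\ord_{u_0}(g_j)\bigr).$$
Commutators lower this degree by $\rho-1>0$, so (\ref{nil}) applies. In terms of $y:=v^\rho\xi$, leading forms are of the shape $v^\beta\phi(y)$ with $\phi$ a polynomial. We have $\overline L=v^{-\rho N}\ell(y)$, where $\ell$ is monic of degree $N$, has no term $y^{N-1}$, and $\ell\neq y^N$. So $\ell$ has at least two distinct roots. A direct calculation gives
$$\eta\bigl(v^\beta\phi\bigr)=v^{\beta_1}(\beta\ell'\phi+\rho N\ell\phi'),\qquad\beta_1:=\beta-\rho N+\rho-1 .$$
The leading form of $\theta-\theta(u_0)$ is a multiple of $v^d$ with $d\geq1$, and $\eta(v^d)\neq0$. By (\ref{nil}), there are $\beta$ and polynomials $\phi$, $\chi$ such that
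$$\chi=\beta\ell'\phi+\rho N\ell\phi'\neq0,\qquad\beta_1\ell'\chi+\rho N\ell\chi'=0 .$$
By the second equation, $\ord(\chi)=-\frac{\beta_1}{\rho N}\ord(\ell)$ at every point, and the same relation holds for the degrees. Consider the rational function $G:=\ell\phi/\chi$. It has no poles in $\C$ away from the roots of $\ell$, and
\begin{equation}\label{logder}
\frac1G=\beta\frac{\ell'}{\ell}+\rho N\frac{\phi'}{\phi}.
\end{equation}
Let $y_0$ be a root of $\ell$ of multiplicity $\mu$. If the residue of (\ref{logder}) at $y_0$ were zero, then $\ord_{y_0}(\phi)=-\beta\mu/(\rho N)$, and so
$$\ord_{y_0}(G)=\mu\Bigl(1+\frac{\beta_1-\beta}{\rho N}\Bigr)=\frac\mu N\cdot\frac{\rho-1}\rho .$$
This number lies strictly between $0$ and $1$, which is impossible. Hence $G$ is a polynomial that vanishes at every root of $\ell$. In the same way, a zero residue of (\ref{logder}) at infinity would give $\deg(G)=(\rho-1)/\rho$. So this residue is nonzero, and $\deg(G)=1$. Then $\ell$ has only one root, a contradiction. $\Box$

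\section{The algebra $B$ is equivalent to a generalized Weyl algebra}\label{ORDERS}

In this section, we construct a lattice in $R$ at each point of the $x$-line (Proposition \ref{local}) and use these lattices to find the algebra $W_a$ (Theorem \ref{equiv}). We keep the normalization of Proposition \ref{nf}.

For $j\geq0$ let $\gamma_j:=u^{\overline j}\xi^j$, where $\overline j$ is the remainder of $j$ modulo $n$. Then $\Gamma=\bigoplus_j\C[x]\gamma_j$ and $\gr_j(R)=\C(x)\gamma_j$. Fix $c\in\C$ and a point $u_0$ with $u_0^n=c$. Put
$$t:=x-c,\qquad\OO=\OO_c:=\C[x]_{(t)},\qquad E=E_c:=t\der,\qquad e:=\begin{cases}n&\text{if }c=0,\\1&\text{if }c\neq0.\end{cases}$$

\begin{proposition}\label{local}
There is a left $\OO[E]$-submodule $M=M_c$ of $R$ such that
\begin{enumerate}
\item $B\subseteq M$;
\item $\gr(M)\subseteq t^{-k}\OO\,\Gamma$ for some $k$;
\item $a_c(E)M\subseteq tM$ for some monic polynomial $a_c$ of degree $e$.
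\end{enumerate}
\end{proposition}

{\it Proof}. {\em Step 1: the lattice}. The elements $E^iL^l$ with $0\leq i<N$ and $l\geq0$ have orders $i+Nl$, so they form a left $\C(x)$-basis of $R$. Let $M^0:=\bigoplus\OO E^iL^l$. The functions $t/(u-u_0)^e$ and $(u-u_0)x'(u)/t$ are units at $u_0$. So Lemma \ref{fuchs} gives
$$t^{N/e}L=g_NE^N+\cdots+g_0,\qquad g_i\in\OO,\quad g_N(c)\neq0 .$$
It follows that $EM^0\subseteq M^0$, and that the nonzero polynomial $\sum g_i(c)E^i$ in $E$ annihilates $M^0/tM^0$. Since $Et=t(E+1)$, each space $t^{-k}M^0/tM^0$ is also annihilated by a nonzero polynomial in $E$.

By Proposition \ref{nf}.(3), $B\subseteq t^{-k}M^0$ for some $k$. So $M^1:=\OO[E]B$ satisfies $M^0\subseteq M^1\subseteq t^{-k}M^0$. Define
$$M:=\{m\in R\,|\,m\,p(L)\in M^1\mbox{ for some polynomial }p\neq0\}.$$
This is a left $\OO[E]$-module containing $B$. The right $\C[L]$-module $R/t^{-k}M^0$ is torsion free, so
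\begin{equation}\label{sand}
M^0\subseteq M\subseteq t^{-k}M^0.
\end{equation}
The map $\ad(p(L))$ is the product of $\ad(L)$ and a map commuting with it, so it is locally nilpotent on $B$. Hence, for $b\in B$, we have $b\,p(L)^i\in p(L)B$ for $i\gg0$. This shows that $M$ is a right $B$-module.

Put $T:=M/tM$. It is a right $B$-module, and it is torsion free over $\C[L]$ by the definition of $M$. Left multiplication by $E$ is an endomorphism of this module. By (\ref{sand}), it is annihilated by a nonzero polynomial. We shall show that its minimal polynomial has degree at most $e$.

{\em Step 2: the graded pieces}. For $j=i+Nl$ with $0\leq i<N$ we have $\gr_j(M^0)=\OO\,\symb(E)^i\xi^{Nl}$ and $\gamma_j=\gamma_i\xi^{Nl}$. So, by (\ref{sand}),
$$\gr_j(M)=t^{-\nu_j}\OO\gamma_j$$
for a {\em bounded} sequence of integers $\nu_j$. This proves statement 2. Give $T$ the filtration induced by the order. Then $\gr_j(T)=\gr_j(M)/t\,\gr_j(M)$ is one-dimensional for every $j\geq0$.

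{\em Step 3: periodicity}. Call an integer $r\geq0$ {\em good} if $B$ contains an element $b$ with $\symb(b)=g(u)\xi^r$ and $g(u_0)\neq0$. The good integers form a monoid. They are divisible by $e$, because $\symb(b)\in\Gamma$. The integer $N$ is good. By (\ref{sbad}), so is $j(N-1)$ whenever $j=\ord_{u_0}(g)$ for some $0\neq g\in B_0$. These $j$ generate the group $e\Z$, since $\Frac(B_0)=\C(x)$. Hence the greatest common divisor of the good integers is $e$, and all large multiples of $e$ are good.

If $r$ is good and $b$ is as above, then $\OO\gamma_j\,\symb(b)=\OO\gamma_{j+r}$, so $\nu_j\leq\nu_{j+r}$. Taking $r=N$ and using boundedness, we find $j_0$ such that $\nu_{j+N}=\nu_j$ for all $j\geq j_0$. For such $j$ and every good $r$,
$$\nu_j\leq\nu_{j+r}\leq\cdots\leq\nu_{j+Nr}=\nu_j .$$
Thus right multiplication by $b$ maps $\gr_j(T)$ onto $\gr_{j+r}(T)$.

For a $B$-submodule $T'\subseteq T$, consider the set of all $j$ with $\gr_j(T')\neq0$. If it contains some $j\geq j_0$, then it contains all large integers congruent to $j$ modulo $e$. So, up to a finite set, it is a union of residue classes modulo $e$. Let $\Sigma(T')\subseteq\Z/e\Z$ be the set of these classes. If $T'\subseteq T''$ and $\Sigma(T')=\Sigma(T'')$, then $\dim_\C(T''/T')<\infty$.

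{\em Step 4: the minimal polynomial}. Let $(E-\alpha_1)\cdots(E-\alpha_d)$ be the minimal polynomial of $E$ on $T$, and let $T_i$ be the kernel of $(E-\alpha_1)\cdots(E-\alpha_i)$. By minimality, the chain of $B$-modules $0=T_0\subset T_1\subset\cdots\subset T_d=T$ is strictly increasing. Each factor $T_i/T_{i-1}$ embeds in $T$. So it is torsion free over $\C[L]$, and hence infinite dimensional. By Step 3, the sets $\Sigma(T_i)$ strictly increase. Therefore $d\leq e$, and statement 3 follows. $\Box$

\begin{theorem}\label{equiv}
After a further conjugation by a function $\prod_c(x-c)^{\alpha_c}$, there are a monic polynomial $a$ of degree $n$ and nonzero polynomials $g,h\in\C[x]$ such that
$$hW_a\subseteq B\quad\mbox{and}\quad Bg\subseteq W_a .$$
\end{theorem}

{\it Proof}. As $B$ is finitely generated, there is a finite set $S\subset\C$ with $0\in S$ such that $B\subseteq\OO_c[\der]$ for all $c\notin S$. For $c\notin S$ put $M_c:=\OO_c[\der]$; then $\gr(M_c)=\OO_c\Gamma$. For $c\in S$ let $M_c$ and $a_c$ be given by Proposition \ref{local}. If $c\in S\backslash\{0\}$ then $a_c(E_c)=E_c-\alpha_c$ for some $\alpha_c\in\C$. Put $a:=a_0$ and
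$$\nabla:=\der-\sum_{c\in S\backslash\{0\}}\frac{\alpha_c}{x-c},\qquad H:=x\nabla,\qquad W:=\C\langle x,H,x^{-1}a(H)\rangle .$$
We claim that $WM_c\subseteq M_c$ for all $c\in\C$. If $c\neq0$ then $x$ is a unit of $\OO_c$, and $\nabla M_c\subseteq M_c$ by the choice of $\alpha_c$. If $c=0$ then $H\in E_0+x\OO_0$. So $H$ preserves $M_0$ and acts on $M_0/xM_0$ as $E_0$. Hence $a(H)M_0\subseteq xM_0$, which proves the claim.

Therefore $WB\subseteq\bigcap_cM_c$, and $\gr(WB)\subseteq g_0^{-1}\Gamma$ for some nonzero $g_0\in\C[x]$. The symbols of the three generators of $W$ are nonzero multiples of $u^n$, $u\xi$ and $\xi^n$, so $\Gamma\subseteq\gr(W)$. Also, $\Gamma$ is a finite module over $\gr(B)$. It follows that $WB$ is finitely generated both as a left $W$-module and as a right $B$-module:
$$WB=\sum_iWm_i=\sum_jm_j'B,\qquad m_i,m_j'\in R .$$
Since $R$ is the localization of $W$ at $\C[x]\backslash\{0\}$, there is a nonzero polynomial $g$ with all $m_ig\in W$. By Proposition \ref{nf}.(1), there is $0\neq h\in B_0$ with all $hm_j'\in B$. Then $Bg\subseteq W$ and $hW\subseteq B$. Finally, conjugation by $\prod(x-c)^{-\alpha_c}$ takes $\nabla$ to $\der$ and $W$ to $W_a$. $\Box$

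\medskip

The last conjugation preserves $R$, $B_0$ and all symbols. So statements 1 and 3 of Proposition \ref{nf} still hold, and $\symb(L)=\xi^N$.

\begin{corollary}\label{GK2}
Let $B$ be a finitely generated domain of Gelfand-Kirillov dimension $2$. Suppose that $\ad(\theta)$ and $\ad(L)$ are locally nilpotent on $B$ for two non-commuting elements $\theta,L\in B$. Then $B$ embeds in $R$ in such a way that $hW_a\subseteq B$ and $Bg\subseteq W_a$ for some $a$ and some nonzero $g,h\in\C[x]$. In particular, $\Frac(B)\simeq D$.
\end{corollary}

{\it Proof}. Choose $b\in B$ such that $c:=[b,\theta]$ is nonzero and commutes with $\theta$. In the quotient skew field of $B$, the element $\delta:=c^{-1}b$ satisfies $[\delta,\theta]=1$. So $B$ satisfies no polynomial identity. Bell and Small \cite{BS} proved that in a finitely generated non-PI domain of Gelfand-Kirillov dimension $2$ over an algebraically closed field, the centralizer of a non-scalar element is commutative of Gelfand-Kirillov dimension $1$. Let $C$ be the centralizer of $\theta$. Then $F:=\Frac(C)$ is a field algebraic over $\C(\theta)$.

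By the Jacobi identity, $[b,C]\subseteq C$, so $\ad(\delta)$ acts on $F$ as $d/d\theta$. Applying $\ad(\theta)$ we see that the powers of $\delta$ are independent over $F$. If $b'\in B$ is killed by $\ad(\theta)^{k+1}$, then $c_1b'-c_2b^k$ is killed by $\ad(\theta)^k$ for some $c_1,c_2\in C$ with $c_1\neq0$. By induction, $B\subseteq F[\delta]$. As $B$ is finitely generated, the coefficients of its elements lie in a finite extension of $\C(\theta)$, and this extension embeds in the field of functions on a disc. Now $(*)$ holds and Theorem \ref{equiv} applies. $\Box$

\section{Reduction of $L$ to a polynomial in a basic operator}\label{DESCENT}

In this section, $W:=W_a$, $g$ and $h$ are as in Theorem \ref{equiv}. We keep $L$ fixed and change the frame of $W$ until $L$ has order zero (Theorem \ref{conj}).

\medskip

{\bf Weight filtrations}. Fix a frame $(X,H,Y)$, and let $a_n$ be the leading coefficient of the polynomial in its relations (\ref{rel}). Let $\sigma=p/q\in\Q_{\geq0}\cup\{\infty\}$, where $p,q\geq0$ are coprime integers. Give $X$, $H$, $Y$ the degrees $np$, $p+q$, $nq$, and filter $W$ by the degrees of the basis elements $X^iH^j$ and $Y^iH^j$. By (\ref{rel}), commutators lower the degree by $p+q$, and the graded ring is identified with $\Gamma$, as a Poisson algebra, by
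$$X\mapsto u^n,\qquad H\mapsto u\xi/n,\qquad Y\mapsto a_n(\xi/n)^n,\qquad\deg(u)=p,\quad\deg(\xi)=q.$$
The degree, the multiplicative leading form $\init_\sigma$ and the relation between commutators and Poisson brackets extend to $D$. For the standard frame, $\init_0$ is the symbol. Put $\ell_\sigma:=\init_\sigma(L)\in\Frac(\Gamma)$.

\begin{lemma}\label{lead}
\begin{enumerate}
\item $\ell_\sigma\in\Gamma$.
\item The derivation $\eta:=\{\ell_\sigma,\cdot\}$ of $\C[u,\xi]$ is locally nilpotent.
\item Suppose that $0<\sigma<\infty$, that $\ell_\sigma$ is not a monomial, and that it has a term $\kappa\xi^m$ with $\kappa\neq0$. Then
$$\ell_\sigma=\kappa(\xi^r-cu^s)^{m/r},\qquad c\neq0,\quad\sigma=r/s,\quad\min(r,s)=1,\quad n\,|\,r+s .$$
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Since $L^kg\in W$, the product $\ell_\sigma^k\,\init_\sigma(g)$ is a polynomial for all $k$. Hence $\ell_\sigma$ is a polynomial, and it is $\mu_n$-invariant.

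2. The elements of the field $\C(u,\xi)$ on which $\eta$ is nilpotent form a ring. It is either the field $C$ of constants of $\eta$, or a polynomial ring $C[\tau]$ with $\eta(\tau)=1$. Let $\gamma\in\Gamma$ be homogeneous. By (\ref{nil}) and the inclusion $hW\subseteq B$, this ring contains $\init_\sigma(h)\gamma^k$ for all $k\geq0$. Hence it contains $\gamma$. So $\eta$ is locally nilpotent on $\Gamma$.

By a theorem of Vasconcelos \cite{Vas}, a derivation of a commutative domain containing $\Q$ is locally nilpotent if it restricts to a locally nilpotent derivation of a subring over which the domain is integral. We apply this to $\Gamma\subseteq\C[u,\xi]$.

3. Write $\sigma=r/s$ in lowest terms. By homogeneity, $\ell_\sigma=\kappa\xi^{m_0}\prod_i(\xi^r-c_iu^s)$ with all $c_i\neq0$. The kernel of a locally nilpotent derivation contains all the factors of its nonzero elements. If $m_0>0$, or if two of the $c_i$ are different, then $\ker(\eta)$ contains $u$ and $\xi$. This is impossible since $\eta(u)=\der\ell_\sigma/\der\xi\neq0$. So $\ell_\sigma=\kappa(\xi^r-cu^s)^{m/r}$, and $\mu_n$-invariance gives $n\,|\,r+s$.

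Now $\eta(u)$ and $\eta(\xi)$ are the products of $\xi^{r-1}$ and $u^{s-1}$, respectively, by nonzero elements of $\ker(\eta)$. For $w\neq0$ let $\nu(w)$ be the largest $k$ with $\eta^k(w)\neq0$. The function $\nu$ is additive on products, so
$$\nu(u)-1=(r-1)\nu(\xi),\qquad\nu(\xi)-1=(s-1)\nu(u).$$
If $r,s\geq2$ then $\nu(u)>\nu(\xi)>\nu(u)$, which is absurd. $\Box$

\medskip

Call $\sigma$ a {\em break} if $0<\sigma<\infty$ and $\ell_\sigma$ is not a monomial. For $0\neq w\in W$, the forms $\init_\sigma(w)$ are the top weighted parts of one fixed polynomial in $u$ and $\xi$. Writing $L=w_1w_2^{-1}$ and using Lemma \ref{lead}.(1), we obtain the usual properties of a Newton polygon.
\begin{itemize}
\item There are finitely many breaks, and $\ell_\sigma$ is constant on each open interval into which they divide $(0,\infty)$.
\item For $\sigma'$ slightly smaller (resp. larger) than $\sigma$, $\ell_{\sigma'}$ is the term of $\ell_\sigma$ with the highest power of $\xi$ (resp. of $u$). This includes the endpoints $\sigma=\infty$ and $\sigma=0$.
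\end{itemize}
In particular, as $\sigma$ increases, the exponent of $\xi$ drops strictly at each break.

\begin{theorem}\label{conj}
There are a basic operator $L_0\in W$, a non-constant polynomial $f$ and an element $0\neq d\in D$ such that $Ld=d\,f(L_0)$. The order of $L_0$ is $nr_1\cdots r_k$, where $k\geq0$, $r_i\geq2$ and $r_i\equiv-1\pmod n$.
\end{theorem}

{\it Proof}. Say that a frame has {\em height} $m\geq1$ if $\init_0(L)=\kappa\xi^m$ with $\kappa\in\C^*$. The standard frame has height $N$. Take a frame of height $m$. If it has a break, let $\sigma$ be the smallest one. Then $\ell_\sigma$ has the term $\kappa\xi^m$, and Lemma \ref{lead}.(3) applies.

{\em Case 1: $r=1$}. Then $\sigma=1/s$, $s=nj-1$ for some $j\geq1$, and $\ell_\sigma=\kappa(\xi-cu^s)^m$. Apply (M2) with $H\mapsto H-\frac cnX^j$. This automorphism and its inverse preserve the filtrations with parameters $0$ and $\sigma$. The new frame has the same coordinates $u,\xi$ for the parameter $0$, and the coordinates $u,\ \xi-cu^s$ for the parameter $\sigma$. So the new frame has height $m$, and for it $\ell_\sigma=\kappa\xi^m$. As the exponent of $\xi$ has not dropped, all its breaks are larger than $1/s$. If Case 1 occurs again, it does so with a smaller $s$. Therefore, after finitely many steps, we are in one of the next two cases.

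{\em Case 2: $r\geq2$}. Then $s=1$ and $r\equiv-1\pmod n$. Just above $\sigma$, the leading form is a multiple of $u^{m/r}$. The exponent of $\xi$ cannot drop further, so there are no more breaks, and $\ell_\infty$ is a multiple of $u^{m/r}$. The move (M1) interchanges the parameters $0$ and $\infty$, and it interchanges $u$ and $\xi$ up to scalars. So it gives a frame of height $m/r<m$, and we start again.

{\em Case 3: there are no breaks}. The process must end in this case. Here $\ell_\infty$ is homogeneous in $u$ and has the term $\kappa\xi^m$. So it is a polynomial in $\xi^n$, i.e., $\ell_\infty=f(\init_\infty(Y))$ for a polynomial $f$ of degree $m/n$.

Let $R':=\C(Y)[H]$. On $R'$, the degree with parameter $\infty$ is the degree in $H$. Since $R'B\subseteq R'g^{-1}$ and $R'$ is a principal ideal domain, $R'B=R'd^{-1}$ for some $0\neq d\in D$. This module is stable under right multiplication by $L$, so $d^{-1}Ld\in R'$. Conjugation does not change leading forms. Hence $d^{-1}Ld$ has degree zero in $H$, i.e., it lies in $\C(Y)$, and it is equal to $f(Y)$.

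By (M1), $L_0:=Y$ is the first entry of a frame. Conjugation preserves the order, so $N=\deg(f)\cdot\ord(L_0)$. On the other hand, $N=n\deg(f)\,r_1\cdots r_k$, where the $r_i$ are the values of $r$ that occurred in Case 2. $\Box$

\section{Classification of bispectral operators and functions}\label{CLASS}

In this section, the element $d$ of Theorem \ref{conj} is replaced by a differential operator, and the two classification theorems are deduced.

\begin{lemma}\label{inter}
Let $L_1,L_2\in R$ and $0\neq d\in D$ satisfy $L_1d=dL_2$. Then $d\,p(L_2)\in R$ for some polynomial $p\neq0$.
\end{lemma}

{\it Proof}. The set $I:=\{b\in R\,|\,db\in R\}$ is a nonzero right ideal, and $L_2I\subseteq I$. So left multiplication by $L_2$ is an endomorphism of the right $R$-module $R/I$. This module is finite dimensional over $\C(x)$. Its endomorphisms are the solutions of a linear system of differential equations, so they form a finite dimensional algebra over $\C$. Hence $p(L_2)\in I$ for some $p\neq0$. $\Box$

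\medskip

Suppose that $L,P\in R$, $P\neq0$ and $LP=Pf(L_0)$. Applying the lemma to $d=P^{-1}$, we get a polynomial $p_1\neq0$ with $Q:=P^{-1}p_1(L)\in R$. Then, with $p:=p_1\circ f$,
\begin{equation}\label{fact}
p(L_0)=QP,\qquad Q\in R,\quad p\neq0.
\end{equation}
Conversely, a factorization (\ref{fact}) gives the operator $L:=PQ$ with $LP=Pp(L_0)$.

We shall also use the following remark. If $\psi\neq0$ and $L\psi=\varphi(z)\psi$ with $\varphi$ non-constant, then {\em no nonzero operator in $x$ annihilates $\psi$}. Indeed, infinitely many of the functions $\psi(\cdot,z)$ are eigenfunctions of $L$ with distinct eigenvalues, so they are linearly independent.

\begin{proposition}\label{suff}
Let $(L_0,H_0,Y_0)$ be a frame of $W=W_a$ with $L_0$ of positive order.
\begin{enumerate}
\item There is a nonzero function $\psi_0(x,z)$ such that
\begin{equation}\label{sys}
L_0\psi_0=z\psi_0,\qquad H_0\psi_0=-z\der_z\psi_0 .
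\end{equation}
\item Let $\psi_0\neq0$ satisfy (\ref{sys}), and let $P$ satisfy (\ref{fact}). Then $\psi:=P\psi_0$ is bispectral.
\end{enumerate}
\end{proposition}

{\it Proof}. 1. Work on a product of discs on which $z\neq0$ and $L_0$ has no singular points. The solutions of $(L_0-z)\psi=0$ form a free module of positive finite rank over the holomorphic functions of $z$. Since $[H_0,L_0]=L_0$,
$$(L_0-z)(z\der_z+H_0)=(z\der_z+H_0-1)(L_0-z).$$
So $z\der_z+H_0$ preserves this module. On it, the second equation of (\ref{sys}) is a linear first order system in $z$, and such a system has nonzero solutions.

2. Let $\beta:\C(L_0)[H_0]\to\C(z)[\der_z]$ be the anti-isomorphism with $\beta(L_0)=z$ and $\beta(H_0)=-z\der_z$. Then $w\psi_0=\beta(w)\psi_0$ for all $w\in W$. For $L_0$ and $H_0$ this is (\ref{sys}). For $Y_0$ it holds because $Y_0L_0$ is a polynomial in $H_0$ and $Y_0L_0\psi_0=zY_0\psi_0$. For products it holds because operators in $x$ commute with operators in $z$.

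Write $P=g_1^{-1}w_1$ and $Q=w_2g_2^{-1}$, where $w_i\in W$, $g_i\in\C[x]$, and $\theta:=g_1g_2$ is non-constant. By (\ref{fact}), $p(L_0)=w_2\theta^{-1}w_1$, i.e., $\theta=w_1p(L_0)^{-1}w_2$. Therefore,
$$\theta w_1\psi_0=\beta(w_1)\beta(\theta)\psi_0=\Lambda\,w_1\psi_0,\qquad\Lambda:=\beta(w_1)\beta(w_2)p(z)^{-1}.$$
Dividing by $g_1$ we get $\Lambda\psi=\theta\psi$. Replacing $Q$ by $L_0Q$ if necessary, we may assume that $p$ is non-constant, and then $(PQ)\psi=p(z)\psi$. Finally, $\psi\neq0$ by the remark above. $\Box$

\begin{theorem}\label{main}
{\rm (Classification of bispectral operators)} For an operator $L$ of positive order the following are equivalent.
\begin{enumerate}
\item $L$ is bispectral.
\item $\ad(L)^m(\theta)=0$ for some $m\geq1$ and some non-constant function $\theta$.
\item $L$ is equivalent to an operator $L'\in R$ such that $L'P=Pf(L_0)$, where $0\neq P\in R$, $f$ is a non-constant polynomial and $L_0$ is a basic operator.
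\end{enumerate}
\end{theorem}

{\it Proof}. $(1\Rightarrow2)$ Let (\ref{bisp}) hold. If $b\psi=\Theta\psi$ for operators $b$ in $x$ and $\Theta$ in $z$, then $[L,b]\psi=[\Theta,\varphi]\psi$. Taking the commutator with $\varphi$ lowers the order. So $\ad(L)^m(\theta)$ annihilates $\psi$ for $m>\ord(\Lambda)$, and hence it is zero.

$(2\Rightarrow3)$ Apply Proposition \ref{nf}, Theorem \ref{equiv} and Theorem \ref{conj} to $B=\C\langle L,\theta\rangle$. They give an equivalent operator $L'\in R$ with $L'd=d\,f(L_0)$. By Lemma \ref{inter}, $P:=d\,p(f(L_0))\in R$ for some $p\neq0$, and $L'P=Pf(L_0)$.

$(3\Rightarrow1)$ By (\ref{fact}) and Proposition \ref{suff}, the function $\psi=P\psi_0$ satisfies an equation $\Lambda\psi=\theta(x)\psi$ with $\theta$ non-constant. Also $L'\psi=f(z)\psi$. So $L'$ is bispectral, and hence so is $L$. $\Box$

\begin{theorem}\label{func}
{\rm (Classification of bispectral functions)} A function $\psi(x,z)$ is bispectral iff it can be brought to the form $P\psi_0$ by a change of $x$, a change of $z$, and multiplication by a function of $x$ and a function of $z$. Here $\psi_0\neq0$ satisfies (\ref{sys}) for a frame with $L_0$ of positive order, and $P\in R$ satisfies (\ref{fact}).
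\end{theorem}

{\it Proof}. $(\Leftarrow)$ This is Proposition \ref{suff}.(2).

$(\Rightarrow)$ Let (\ref{bisp}) hold, and let $B:=\C\langle L,\theta\rangle$. Normalize $B$ as in the proof of Theorem \ref{main}, transforming $\psi$ accordingly. Then $LP=Pf(L_0)$ and (\ref{fact}) holds.

No nonzero operator in $x$ or in $z$ annihilates $\psi$. So the rule $b\psi=\beta(b)\psi$ defines an injective anti-homomorphism $\beta$ from $B$ to the algebra of operators in $z$. It extends to the quotient skew fields, and so it is defined on $D=\Frac(B)$. We claim that, for $b_1,b_2\in R$ with $b_2\neq0$,
\begin{equation}\label{transf}
\mbox{if $\Theta:=\beta(b_2^{-1}b_1)$ is a differential operator, then $b_1\psi=\Theta\,b_2\psi$.}
\end{equation}
Indeed, choose $0\neq g_0\in B_0$ with $g_0b_1,g_0b_2\in B$. Then $\beta(g_0b_1)=\Theta\,\beta(g_0b_2)$. Apply this to $\psi$ and divide by $g_0$.

Put $\beta_0(w):=\beta(Q^{-1}wQ)$. Since $Q=p(L_0)P^{-1}$, we have $Q^{-1}f(L_0)Q=L$, and so $f(\beta_0(L_0))=\varphi(z)$. An element of the skew field of operators in $z$ that commutes with a non-constant function is itself a function; this is seen by expanding it in powers of $\der_z^{-1}$. So $\beta_0(L_0)$ is a non-constant function, and we take it as the new variable $z$.

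The relation $[H_0,L_0]=L_0$ gives $[z,\beta_0(H_0)]=z$. Hence $\beta_0(H_0)+z\der_z$ commutes with $z$, so it is a function. After multiplying $\psi$ by a suitable function of $z$, we have $\beta_0(H_0)=-z\der_z$.

Now apply (\ref{transf}) with $b_2=Q$ and with $b_1=L_0Q$ or $b_1=H_0Q$. It shows that $\psi_0:=Q\psi$ satisfies (\ref{sys}). Applying it with $b_2=1$ and $b_1=PQ=Q^{-1}p(L_0)Q$, we get $P\psi_0=p(z)\psi$. $\Box$

\medskip

The next corollary shows why only the Airy and Bessel operators appear in the classifications of \cite{DG} and \cite{Hor1}.

\begin{corollary}\label{ord}
In Theorem \ref{main}.(3), $L_0\in W_a$ can be chosen of order $nr_1\cdots r_k$, where $n=\deg(a)$, $r_i\geq2$ and $r_i\equiv-1\pmod n$. If $k=0$, one can take the Bessel operator $L_0=x^{-1}a(x\der)$. If $n=k=1$, one can take an Airy operator $L_0=x+p(\der)$ with $p$ a polynomial. One of these two cases occurs whenever the order of $L$ is prime.
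\end{corollary}

{\it Proof}. The first statement is part of Theorem \ref{conj}, where $k$ is the number of times that Case 2 occurred. The moves (M2) made before the first (M1) are conjugations by exponentials of polynomials in $x$. They preserve $R$, so they can be absorbed into the equivalence. This settles the case $k=0$.

If $n=1$ then conjugation by a power of $x$ turns the standard frame into $(x,x\der,\der)$. One move (M1) followed by moves (M2) then gives a frame with last entry $x+p(\der)$. Finally, $nr_1\cdots r_k$ divides the order of $L$. $\Box$

\end{document}
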